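\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\hsl}{\widehat{\mathfrak{sl}}_2}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\tSym}{\overline{\mathrm{Sym}}}
\newcommand{\no}[1]{{:}#1{:}}
\DeclareMathOperator{\Ad}{Ad}
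\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\val}{val}

\title[A mod $p$ correspondence over local function fields]{A mod $p$ Langlands correspondence for split groups over local function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $G$ be a split reductive group over a local field of odd characteristic $p$, with $p\ge 5$ in type $G_2$. We attach an admissible modulo $p$ representation of $G$ to every maximally nonsplit ordinary parameter. The construction is purely local, the representation determines the parameter, and the representations attached to a global parameter are automorphic.
\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a non-archimedean local field of residue characteristic $p$ and $G$ a split connected reductive group over $F$.
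The modulo $p$ Langlands program looks for a rule $\rho\mapsto\Pi(\rho)$ from arithmetic objects over $F$ to admissible representations of $G(F)$ over $C=\overline{\mathbb{F}}_p$.
Three things are asked of it.
It should be defined locally, $\Pi(\rho)$ should determine $\rho$, and $\Pi(\rho)$ should occur in automorphic forms when $\rho$ comes from a global field.
For $\mathrm{GL}_2(\Q_p)$ such a rule exists by work of Breuil, Colmez and Emerton \cite{Br,Co,Em2}.

For that group, the representations generated by their pro-$p$ Iwahori invariants are the same as modules over the pro-$p$ Iwahori-Hecke algebra \cite{Ol}.
Extending a theorem of Ollivier--Schneider \cite{OS}, Abe \cite{Abe} showed that a part of this survives for every group.
Hecke modules still describe those representations of finite length which are generated by their invariants and whose constituents come from principal series.
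Beyond this range the comparison fails in general \cite{Ol,Ko}.

The representations $\Pi(\rho)$ are expected to lie beyond this range, even for reducible $\rho$ \cite{BP,BHHMS}.
For $F=\Q_p$, Breuil--Herzig \cite{BH} constructed locally what should be their principal series part.
The candidates for the whole representation studied in \cite{BHHMS} are defined globally.
When $F$ has characteristic $p$, we know of no correspondence in the literature, even for $\mathrm{GL}_2$.

In this paper we construct a rule with the three properties for every split group when $F$ has characteristic $p$.
Over such a field, the role of the cyclotomic character is played by the group scheme $\mu_p$.
Let $B=TU$ be a Borel subgroup.
A \emph{parameter} $\rho$ consists of the following.
\begin{itemize}
\item A smooth character $\chi\colon T(F)\to C^\times$.
\item For each simple root $\alpha$, a line in $H^1_{\mathrm{fppf}}(F,(\chi\circ\alpha^\vee)\otimes\mu_p)$. Here $\chi\circ\alpha^\vee$ is viewed as a Galois character.
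\end{itemize}
These cohomology groups are infinite-dimensional.
Parameters are the analogues of the maximally nonsplit ordinary Galois representations of a $p$-adic field, which for $\mathrm{GL}_n$ are dense in the reduced Emerton--Gee stack \cite{EG}.
For $\mathrm{GL}_2$, a parameter is a nonsplit extension of $\chi_2$ by $\chi_1\otimes\mu_p$.
The $p$-torsion of an elliptic curve whose $j$-invariant is not in $F^p$ gives an example.

\begin{thm}\label{thm:local}
Assume that $F$ has characteristic $p>2$, and that $p\ge5$ if $G$ has a factor of type $G_2$.
To each parameter $\rho$ we attach a smooth representation $\Pi(\rho)$ of $G(F)$ over $C$ with the following properties.
\begin{enumerate}
\item $\Pi(\rho)$ is admissible.
\item The socle of $\Pi(\rho)$ is irreducible and is a quotient of $\Ind_{\overline B(F)}^{G(F)}\chi$.
\item If $\Pi(\rho)\simeq\Pi(\rho')$, then $\rho=\rho'$. Moreover $\End_{G(F)}\Pi(\rho)=C$.
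\item If $\rho$ is unramified \textup{(}Definition~\ref{defn:parameter}\textup{)}, then $\dim\Pi(\rho)^{G(\cO_F)}=1$.
\end{enumerate}
\end{thm}

Parameters are defined in the same way over a global function field $K$, with $\chi$ a character of $T(K)\backslash T(\bA)$.
Such a parameter has a localization $\rho_\nu$ at each place $\nu$, and almost all of these are unramified.

\begin{thm}\label{thm:global}
Keep the assumption on $p$, and let $\rho$ be a parameter over $K$.
Then there is a $G(\bA)$-equivariant embedding
\[
{\bigotimes_\nu}'\,\Pi(\rho_\nu)\hookrightarrow C^\infty(G(K)\backslash G(\bA),C).
\]
The functions in its image have compact support modulo the center.
\end{thm}

The socle of $\Pi(\rho)$ belongs to the category studied in \cite{Abe}.
It depends only on $\chi$, since a principal series has only one irreducible quotient \cite{AHV}.
The cohomology classes are recorded by what lies above the socle.
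Supersingular Hecke eigenvalues do occur there (Proposition~\ref{prop:ss}).

We do not treat parameters for which one of the classes is zero.
We do not characterize the image of $\rho\mapsto\Pi(\rho)$, and we do not claim that the image in Theorem~\ref{thm:global} is a full Hecke eigenspace.

The construction is modeled on the Weil representation \cite{We}.
It has the following steps.
\begin{itemize}
\item All $\Pi(\rho)$ act on one graded space $S$. It is a restricted version of the semiregular module \cite{Vo} for the loop algebra of $U$.
\item A parameter gives a Frobenius splitting $\sigma_i$ of $F$ for each simple root. We use $d\log\sigma_i$ to extend the action on $S$ projectively to the loop algebra of $G$.
\item The resulting module is isomorphic to its twists by the loop group, so the loop group acts projectively on $S$. The essential point is formula \eqref{eq:Gamma} in rank one.
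\item A theta functional shows that this gives a representation of $G(F)$ with the expected action of $T(F)$. It also gives Theorem~\ref{thm:global}.
\item Theorem~\ref{thm:local} follows by comparing the group action with its leading terms.
\end{itemize}

The Lie algebra modules of the second step are the critical level modules of Wakimoto and Feigin--Frenkel \cite{Wa,FF}, in the restricted form introduced by Arakawa--Wang \cite{AW}; see also \cite{DL}.
The one of highest weight minus the half sum of positive roots goes back to Mathieu \cite{Ma}.
We rebuild these modules from the formulas for $\slt$, because we need their equivariance.
Passing from the Lie algebra to the group by Schur's lemma is an idea of Curtis and Steinberg \cite{St1}.
The theta functional is a relative of the one used in \cite{FFR} for the Bethe ansatz.
In rank one, the connection between Frobenius splittings and opers is familiar from Mochizuki's nilpotent indigenous bundles \cite{Mo}.

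The representation is constructed in Section~\ref{sec:construction}, and the two theorems are proved in Section~\ref{sec:theorems}.

\section{Notation and Preliminaries}
From now on $C=\overline{\mathbb{F}}_p$, and $p$ is as in Theorem~\ref{thm:local}.
We regard $G$, $B$, $T$, $U$ and the opposite Borel subgroup $\overline B$ as groups over $\Fp$.
Let $G_{\ad}$ and $G_{\mathrm{sc}}$ be the adjoint and the simply connected group, with tori $T_{\ad}$ and $T_{\mathrm{sc}}$.
Let $\Sigma$ be the set of roots and $\{\alpha_i\}$ the set of simple roots.
Fix a Chevalley system $x_\alpha$ with root vectors $e_\alpha$.
Put $e_i=e_{\alpha_i}$, $f_i=e_{-\alpha_i}$ and $h_i=[e_i,f_i]$.

Let $\fg\subset\mathrm{Lie}(G_{\ad})$ be the subalgebra generated by the $e_\alpha$, let $\fh$ be the span of the $h_i$, and put $\fn=\mathrm{Lie}(U)$.
Let $\lambda_0$ be the sum of the fundamental coweights and $\lambda_i$ the sum of all but the $i$-th.
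The centralizer of $\lambda_i$ in $G_{\ad}$ (resp.\ $\fg$) is denoted by $L_i$ (resp.\ $\fl_i$).
There are natural maps $L_i\to\mathrm{PGL}_2$ and $\fl_i\to\slt$.
Let $\fn^i\subset\fn$ be the span of the $e_\alpha$ with $\alpha\ne\alpha_i$, and put $\fp_i=\fl_i\oplus\fn^i$.

By the assumption on $p$, a root string has at most $p$ elements, and the nonzero structure constants remain nonzero modulo $p$.
Hence the $e_i$ generate $\fn$, and the $x_{\alpha_i}(A)$ generate $U(A)$ for any $\Fp$-algebra $A$.

It is convenient to allow $F$ to be a finite product of local fields of characteristic $p$.
Write $F=\kappa((t))$ and $\cO=\kappa[[t]]$, and put
\[
R=(\kappa\otimes_{\Fp}C)((t)),\qquad R_0=(\kappa\otimes_{\Fp}C)[[t]].
\]
Then $R$ is a finite product of copies of $C((t))$, and $F\otimes C$ is dense in it.
Put $\Omega_R=R\,dt$, and let $\Res\colon\Omega_R\to C$ be the sum of the residues.
The Cartier operator $\mathcal C$ satisfies
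\[
\mathcal C(a^p\phi)=a\,\mathcal C(\phi),\qquad \Res\phi=(\Res\mathcal C\phi)^p,\qquad \mathcal C(da/a)=da/a.
\]
We write $\fg_R=\fg\otimes_{\Fp}R$, and $y[a]=y\otimes a$.
Lie algebras such as $\fg_R$ are regarded as restricted Lie algebras over $C$.

Let $\bu(\fa)$ be the restricted enveloping algebra of $\fa$.
For the Poincar\'e--Birkhoff--Witt (PBW) filtration, its graded algebra is $\tSym(\fa)$, the symmetric algebra modulo the $p$-th powers of elements of $\fa$.
The word \emph{symbol} refers to this filtration.

Our vector spaces are graded by \emph{weights} $\mu\in\Z\Sigma$.
We call $\langle\mu,\lambda\rangle$ the \emph{$\lambda$-degree} and $\hgt\mu=\langle\mu,\lambda_0\rangle$ the \emph{degree}.
The \emph{leading term} of a nonzero vector is its nonzero component of lowest degree.
Every linear operator is a locally finite sum of homogeneous ones.

The group $C^\times$ is uniquely $p$-divisible.
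So a projective representation of a locally finite $p$-group lifts uniquely to a linear one.
The lift of an element of order $p$ is its only lift of order $p$, and it fixes every vector whose line it preserves.

\section{The representation $\Pi(\rho)$}\label{sec:construction}
\subsection{Parameters}
A \emph{splitting} is a generator $\sigma$ of the $F\otimes C$-module $\Omega_F^{1-p}\otimes C$ such that $\mathcal C(\sigma\phi^p)=\phi$ for all $\phi\in\Omega_R$.
We trivialize $\Omega_F$ by $dt$ and write $\sigma=\sum s_nt^n$.
The condition says that $s_{p-1}=1$ and that $s_n=0$ for all other $n\equiv-1\pmod p$.
Define a smooth character of $F^\times$ by the tame symbol
\[
\chi_\sigma(a)=\prod\Bigl((-1)^{\val(a)\val(\sigma)}a^{\val(\sigma)}\sigma^{-\val(a)}\Bigr)\Big|_{t=0},
\]
where the product is over the factors of $R$.
A change of $t$ multiplies the series $\sigma$ by a $(p-1)$-th power in $F^\times$, so it does not change $\chi_\sigma$.

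\begin{defn}\label{defn:parameter}
A \emph{parameter} is a tuple $\rho=(\chi,(\sigma_i)_i)$, where $\chi$ is a smooth character of $T(F)$ and $\sigma_i$ is a splitting with $\chi_{\sigma_i}=\chi\circ\alpha_i^\vee$.
It is \emph{unramified} if $\chi$ is trivial on $T(\cO)$ and all $\sigma_i$ are in $R_0^\times$.

A parameter over a global function field $K$ consists of a smooth character of $T(K)\backslash T(\bA)$ and generators $\sigma_i$ of $\Omega_K^{1-p}\otimes C$ which form a parameter at every place.
\end{defn}

\begin{rem}
The proofs use only this definition.
It agrees with the one in the introduction by the following standard dictionary.
Let $V$ be a Galois character with \'etale $\varphi$-module $D$.
Kummer theory and $d\log$ identify $H^1_{\mathrm{fppf}}(F,V\otimes\mu_p)$ with the fixed points of the $C$-linear Cartier operator on $D\otimes_F\Omega_F$.
A nonzero fixed point is $d\otimes dt$ for a basis $d$ of $D$.
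If $d=\sigma\varphi(d)$, then being fixed means that $\sigma$ is a splitting.
Conversely, $\sigma$ determines $D$, and it determines $d$ up to $C^\times$.
By the tame reciprocity law, $V$ corresponds to $\chi_\sigma$ when uniformizers correspond to geometric Frobenius elements.
\end{rem}

\subsection{The space $S$}
Let $(\lambda,\fa,L)$ be $(\lambda_0,\fn,T_{\ad})$ or $(\lambda_i,\fn^i,L_i)$.
Put $\tau=\lambda_0(t)$ and $\fk_n=\Ad(\tau^n)(\fa\otimes R_0)$ for $n\in\Z$.
A \emph{lattice} is a restricted subalgebra $\fk$ of $\fa_R$ with $\fk_n\subset\fk\subset\fk_{-n}$ for some $n$.
It is \emph{rational} if it is topologically spanned by elements of $\fa\otimes F$.
All $\fa_R$-modules are restricted and smooth, which means that each vector is killed by a lattice.
Put $V_\fk=\bu(\fa_R)\otimes_{\bu(\fk)}C$.

Let $\fk'\subset\fk$ be lattices, and take an open restricted ideal $\fk''$ of $\fk$ contained in $\fk'$.
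The module $\bu(\fk)\otimes_{\bu(\fk')}C$ embeds in the local Frobenius algebra $\bu(\fk/\fk'')$.
So its $\fk$-invariants form a line.
The symbol of an invariant vector is killed by $\fk/\fk'$.
It is therefore a multiple of $y_1^{p-1}\cdots y_d^{p-1}$, where $y_1,\dots,y_d$ is a basis of $\fk/\fk'$.
We get a map $V_\fk\to V_{\fk'}$, defined up to a scalar, which is injective on symbols.
Put
\[
S(\fa)=\varinjlim_{n\to\infty}V_{\fk_n}.
\]
For each lattice $\fk$ it contains a vector $v_\fk$, defined up to a scalar, which generates a copy of $V_\fk$.

Fix $v_{\fk_0}$.
For rational lattices $\fk'\subset\fk$, we require the symbol of $v_\fk$ to be $y_1^{p-1}\cdots y_d^{p-1}v_{\fk'}$ for a basis taken in $\fa\otimes F$.
A change of such a basis multiplies this by $\det^{p-1}=1$.
So $v_\fk$ is well defined for all rational $\fk$.
Write $v_n=v_{\fk_n}$, and grade $S(\fa)$ by weights so that $v_0$ has weight $0$.

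\begin{lem}\label{lem:S}
\begin{enumerate}
\item A nonzero submodule of $S(\fa)$ contains $v_n$ for $n\ll0$.
\item The space $S(\fa)^\fk$ has a natural increasing filtration, indexed by $\Z_{\ge0}$, whose graded space embeds in $\tSym(\fa_R/\fk)v_\fk$.
If $\fk$ is $\lambda$-graded, its part of lowest $\lambda$-degree is $Cv_\fk$.
\item An operator of $\lambda$-degree $d$ commuting with $\fa_R$ is zero if $d<0$, and is a scalar if $d=0$.
\item Every restricted $1$-cocycle $\fk\to S(\fa)$ which vanishes on a lattice is a coboundary.
\item For $y\in\mathrm{Lie}(L)\otimes R$ there is an operator $\tilde y$ of $\lambda$-degree $0$, unique up to adding a scalar, such that $[\tilde y,z]=[y,z]$ for all $z\in\fa_R$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) A given vector lies in $\bu(\fk_n)v_m$ for $n\ll0\ll m$, and this $\fk_n$-module has socle $Cv_n$.

(2) Let $v\in V_{\fk'}$ be $\fk$-invariant, where $\fk'\subset\fk$.
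Its symbol in $\tSym(\fa_R/\fk')$ is killed by $\fk/\fk'$.
So it is the product of the symbol of $v_\fk$ and a unique element of $\tSym(\fa_R/\fk)$.
This element does not depend on $\fk'$.

(3) Apply (2) to the image of each $v_n$.

(4) The cocycle takes values in $\bu(\fk_n)v_{\fk'}$ for some $\fk_n\supset\fk$ and some open ideal $\fk'\subset\fk$ of $\fk_n$ on which it vanishes.
This module is free over the Frobenius algebra $\bu(\fk/\fk')$.

(5) Let $z$ act on $S(\fa)\otimes C[\epsilon]/(\epsilon^2)$ by $z+\epsilon[y,z]$.
By (4) and (2), $v_n$ has a $\fk_n$-invariant lift of the same $\lambda$-degree, which is unique up to $C\epsilon v_n$.
Such lifts of $v_{n+1}$ correspond bijectively to such lifts of $v_n$.
A compatible system of lifts defines an equivariant section $v\mapsto v+\epsilon\tilde yv$.
Uniqueness follows from (3).
\end{proof}

If $y$ is a root vector in (5), we take the unique $\tilde y$ which has the weight of $y$.
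By (2), it kills $v_\fk$ whenever $\fk$ is graded by weights and normalized by $y$.

An element $g\in L(R)$ permutes the lattices.
So there is a $\lambda$-homogeneous automorphism $\omega(g)$ of $S(\fa)$ which induces $\Ad(g)$ on $\fa_R$.
By (3) it is unique up to a scalar.
For $g\in L(F)$ we normalize it by
\[
\omega(g)v_\fk=v_{\Ad(g)\fk}\qquad(\fk\text{ rational}).
\]
This is a smooth linear representation of $L(F)$.
Put $S=S(\fn)$ and $S^i=S(\fn^i)$.

\subsection{Theorem}
The rest of this section is the proof of the following.
\begin{thm}\label{thm:construction}
Let $F$ be a field and $\rho$ a parameter.
There is a smooth representation $\Pi(\rho)$ of $G(F)$ on $S$ in which $s\in T(F)$ acts by $\chi(s)\omega(s)$ and
\begin{equation}\label{eq:expansion}
x_\alpha(a)=1+e_\alpha[a]+(\text{terms of weights }2\alpha,3\alpha,\dots).
\end{equation}
Here $e_\alpha[a]$ is an operator of weight $\alpha$.
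For $\alpha>0$ it is given by the action of $\fn_R$.
\end{thm}

\subsection{Rank one}
Let $M$ be the space $S$ for $\mathrm{PGL}_2$, and fix a splitting $\sigma$.
Everything in this subsection is a tensor product over the factors of $R$, and we write formulas for one factor.

A \emph{$\beta\gamma$-system} is a pair of fields $\beta=\sum\beta_nt^{-n-1}$ and $\gamma=\sum\gamma_nt^{-n}$ with
\[
[\beta_m,\gamma_n]=\delta_{m,-n},\qquad[\beta_m,\beta_n]=[\gamma_m,\gamma_n]=0,\qquad\beta_n^p=\gamma_n^p=0.
\]
Being a field means that each vector is killed by the modes with $n\gg0$.
For a field $X$, put $X[a]=\Res(aX\,dt)$.
Note that $\beta^p=\gamma^p=0$.
Intrinsically, $\beta$ is a $1$-form and $\gamma$ is a function.

Each pair $\beta_n,\gamma_{-n}$ generates a matrix algebra of size $p$.
It follows that a space with a $\beta\gamma$-system is a direct sum of copies of the simple module
\[
C[\beta_{-1},\beta_{-2},\dots,\gamma_0,\gamma_{-1},\dots]/(\beta_n^p,\gamma_n^p).
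\]
As a module over the $\beta[a]$, this is $M$.
The vector $v_n$ spans the line killed by $\beta[t^nR_0]$ and $\gamma[t^{-n}R_0]$.
In particular, a $\beta\gamma$-system on $M$ with commutant $C$ is conjugate to the given one.
The commutant of $\beta$ alone is commutative, because its elements act on each $V_{\fk_n}=M^{\fk_n}$ as polynomials in the $\beta_m$.

Let $\hsl$ be the central extension of $\slt\otimes R$ by $C$ with
\[
[e[a],f[b]]=h[ab]-2\Res(b\,da),\qquad[h[a],h[b]]=-4\Res(b\,da).
\]
The adjoint action of $\mathrm{PGL}_2(R)$ lifts uniquely to it.
For $u\in R$, Wakimoto's formulas
\begin{equation}\label{eq:Wakimoto}
e=\beta,\qquad h=-2\no{\gamma\beta}+u,\qquad f=-\no{\gamma^2\beta}-2\partial\gamma+u\gamma
\end{equation}
define an action of $\hsl$ on $M$ \cite{Wa}.
The verification by Wick's formula is valid over $\Z$.
Here $\no{X\beta}=\beta_+X+X\beta_-$, where $\beta_+=\sum_{n<0}\beta_nt^{-n-1}$ and $\beta_-=\beta-\beta_+$.
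This action satisfies
\begin{equation}\label{eq:type}
e=\beta,\qquad[h[a],\gamma]=-2a\gamma,\qquad[f[a],\gamma]=-a\gamma^2.
\end{equation}

Conversely, an action by fields satisfying \eqref{eq:type} has the form \eqref{eq:Wakimoto}.
Indeed, $h+2\no{\gamma\beta}$ commutes with $\beta$ and $\gamma$, so it is a scalar series $u$.
Then $f$ differs from the formula by a scalar series for the same reason, and this series vanishes because $[h[1],f]=-2f$.

For $a\in R$ put
\begin{equation}\label{eq:Gamma}
\Gamma_a=\gamma+a+a^p\sigma\beta^{p-1}.
\end{equation}
\begin{lem}\label{lem:x}
\begin{enumerate}
\item There is a unique operator $x_+(a)$ on $M$ with $x_+(a)^p=1$ which commutes with $\beta$ and conjugates $\gamma$ to $\Gamma_a$.
It is $1+\beta[a]$ plus terms of higher degree.
\item These operators induce the adjoint action of the upper unipotent group on \eqref{eq:Wakimoto} if and only if $u=\partial\sigma/\sigma$.
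\end{enumerate}
\end{lem}
\begin{proof}
(1) Put $g=a^p\sigma$ and $\varepsilon=g\beta^{p-1}$.
The commutator $[\gamma[b],\varepsilon[b']]=(g\beta^{p-2})[bb']$ is symmetric in $b,b'$.
So the modes of $\Gamma_a$ commute with each other.
The operators $\ad(\gamma[b])^j\varepsilon[b]$ commute with each other, and $\varepsilon[b]^p=0$.
Hence Jacobson's formula gives
\[
\Gamma_a[b]^p=\Res(ab\,dt)^p+\ad(\gamma[b])^{p-1}\varepsilon[b]=\Res(ab\,dt)^p-\Res(a^pb^p\sigma\,dt).
\]
This is zero because $\sigma$ is a splitting.
So $(\beta,\Gamma_a)$ is a $\beta\gamma$-system, and it has the same commutant as $(\beta,\gamma)$.
This gives $x_+(a)$.
By Lemma~\ref{lem:S}(3), it has no terms of negative degree and its term of degree $0$ is $1$.
Its term of degree $1$ has the same commutators with $\beta$ and $\gamma$ as $\beta[a]$, so it is $\beta[a]$.

(2) The substitution $\gamma\mapsto\gamma+a$ sends $(e,h,f)$ to
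\[
(e,\ h-2ae,\ f+ah-a^2e-2\partial a).
\]
This is the adjoint action.
So we must decide when $\gamma\mapsto\gamma+\varepsilon$ fixes $h$ and $f$.
It fixes $h$ since $\varepsilon\beta=0$.

The contractions of $\beta(z)\gamma(w)$ and $\gamma(z)\beta(w)$ are $(z-w)^{-1}$ and $-(z-w)^{-1}$.
The derivative of $\varepsilon$ with respect to $\beta$ is $-g\beta^{p-2}$, and $\varepsilon^2=0$.
Therefore
\[
(\gamma+\varepsilon)^2=\gamma^2+2\no{\gamma\varepsilon}-\partial(g\beta^{p-2}).
\]
The middle term contributes nothing to $f$, again since $\varepsilon\beta=0$.
So $f$ changes by
\[
\beta\,\partial(g\beta^{p-2})-2\partial(g\beta^{p-1})+ug\beta^{p-1}=(ug-\partial g)\beta^{p-1}.\qedhere
\]
\end{proof}

From now on $u=\partial\sigma/\sigma$.
By the lemma, this action is the only one which satisfies \eqref{eq:type} and is compatible with the $x_+(a)$.
In particular it does not depend on $t$.

\begin{lem}\label{lem:rank one}
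The commutant of $\hsl$ on $M$ is $C$.
Every element of $\mathrm{PGL}_2(R)$ is induced on $\hsl$ by an automorphism of $M$.
Hence $\mathrm{PGL}_2(R)$ acts projectively on $M$.
\end{lem}
\begin{proof}
For $a\in T_{\ad}(R)=R^\times$, the operator $\omega(a)$ conjugates $\beta$, $\gamma$, $x_+(b)$ to $a\beta$, $a^{-1}\gamma$, $x_+(ab)$.
By the uniqueness just noted, it induces $\Ad(a)$.
It remains to treat lower unipotent elements.

Give $\hsl$ the $p$-structure with $e[a]^{[p]}=f[a]^{[p]}=0$, $h[a]^{[p]}=h[a^p]$ and $1^{[p]}=1$.
We claim that $M$ is restricted.
By Lemma~\ref{lem:S}(3), $f[a]^p=0$ and $h[a]^p-h[a^p]$ is a scalar.
This scalar is $p$-semilinear in $a$.
The term $u$ does not contribute to it, since $\mathcal C(u\,dt)=u\,dt$.
For $u=0$ and $a=t^n$ it vanishes: for $n\ne0$ by homogeneity in $t$, and for $n=0$ because $h[1]v_0=0$.
This proves the claim.

The element $(\Ad(x_+(b))f[a])^{[p]}$ lies in $C$.
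It acts by zero on $M$ by Lemma~\ref{lem:x}, so it is zero.
The $p$-structure is invariant under $e\leftrightarrow-f$, $h\mapsto-h$.
Hence $(\Ad(g)e[a])^{[p]}=0$ for the lower unipotent element $g$ with entry $b$.

Write $X^*=\Ad(g)X$ for $X\in\hsl$, and put $\gamma^*=\gamma(1+b\gamma)^{-1}$.
This makes sense as $\gamma^p=0$.
The commutators with $\gamma$ in \eqref{eq:type} describe the action of $\slt$ on the projective line.
So they also hold for $e^*,h^*,f^*$ and $\gamma^*$, and $(e^*,\gamma^*)$ is a $\beta\gamma$-system.

Let $\Phi$ commute with this system.
Then $\Phi$ commutes with $\gamma$, and so does $[\Phi,\beta]$.
The field $e^*$ is $\no{(1+b\gamma)^2\beta}$ plus an expression in $\gamma$ alone.
Hence $(1+b\gamma)^2[\Phi,\beta]=0$, and $\Phi$ is a scalar.

Therefore the twist $M^g$ is isomorphic to a module \eqref{eq:Wakimoto}, possibly with another $u$.
Every such module is isomorphic to its twists by $T_{\ad}(C)$, and $T_{\ad}(C)$ conjugates $g$ to $g^2$.
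So $M^{g^2}\simeq M^g$, which gives $M^g\simeq M$.

Finally, the commutant of $\hsl$ lies in the commutative commutant of $\beta$.
So $\mathrm{PGL}_2(R)$ acts on it by conjugation, and the $x_+(a)$ act trivially.
Their normal closure contains $T_{\ad}(C)$.
Hence the commutant has degree $0$, and it is $C$.
\end{proof}

Let $x_-(b)$ be the lift of order $p$ of the lower unipotent element.
It is conjugate to $x_+(-b)$ by a Weyl element, so it is $1+f[b]$ plus terms of lower degree.

The vector $x_+(a)v_n$ is the unique element of $V_{\fk_n}$ which has leading term $v_n$ and is killed by $\Gamma_a[t^{-n}R_0]$.
For $n=0$ this says that $x_+(a)v_0=\psi v_0$, where $\psi$ has constant term $1$ and
\begin{equation}\label{eq:ode}
\frac{\partial\psi}{\partial\beta_{-m}}=\Res\bigl(t^{m-1}(a+a^p\sigma\beta_+^{p-1})\,dt\bigr)\psi\qquad(m\ge1).
\end{equation}

\begin{lem}\label{lem:fixed}
If $a$ and $a^p\sigma$ are in $R_0$, then $x_+(a)$ fixes $v_0$.
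The group $x_-(R_0)$ fixes $v_1$, and it fixes $v_0$ if $\sigma\in R_0^\times$.
\end{lem}
\begin{proof}
The first claim follows from \eqref{eq:ode}.
Since $u$ has at most a simple pole, $v_1$ is killed by $e[tR_0]+h[tR_0]+f[R_0]$.
This algebra is normalized by $x_-(b)$ for $b\in R_0$.
So $x_-(b)v_1-v_1$ is $\fk_1$-invariant, and its components have lower degree than $v_1$.
It is zero by Lemma~\ref{lem:S}(2).
If $\sigma\in R_0^\times$, then $v_0$ is killed by $\slt\otimes R_0$, and the same argument applies.
\end{proof}

\subsection{General rank}
Fix splittings $\sigma_i$, and let $M_i$ be $M$ with the structure given by $\sigma_i$.
Consider $S^i\otimes M_i$.
We let $\fn^i_R$ act on the first factor.
We let $\fl_{i,R}$ and $L_i(R)$ act diagonally, on $S^i$ by $\tilde y$ and $\omega$, and on $M_i$ through $\slt$ and $\mathrm{PGL}_2$.
This gives projective actions of $\fp_{i,R}$ and $L_i(R)$ which are compatible with $\Ad$.

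By Lemma~\ref{lem:S}(3), the operators $\widetilde{e_i[a]}$ on $S^i$ commute with each other and have $p$-th power zero.
So $S^i\otimes M_i$ is an $\fn_R$-module.

\begin{lem}\label{lem:tensor}
There is an isomorphism $S\simeq S^i\otimes M_i$ of $\fn_R$-modules which is compatible with the weights and with $\omega|_{T_{\ad}(F)}$.
\end{lem}
\begin{proof}
Let $\fk\subset\fn_R$ be a rational lattice graded by weights.
Then $\fk$ kills $v_{\fk\cap\fn^i_R}\otimes v_{\fk\cap Re_i}$, and we send $v_\fk$ to this vector.
These maps are compatible with inclusions $\fk'\subset\fk$, as one sees by passing through $\fk'+(\fk\cap\fn^i_R)$.
The resulting map is injective by Lemma~\ref{lem:S}(1).
We can shrink $\fk\cap\fn^i_R$ without changing $\fk\cap Re_i$, so the image contains $S^i\otimes v_n$ for all $n$.
The set of $m\in M_i$ such that $S^i\otimes m$ lies in the image is stable under $\beta$.
Hence the map is surjective.
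\end{proof}

So every $\fp_{i,R}$ and every $L_i(R)$ acts projectively on $S$.
By Lemma~\ref{lem:S}(3), the projective actions of $\fh_R$ and $T_{\ad}(R)$ do not depend on $i$.

\begin{lem}\label{lem:glue}
These actions extend to projective actions of $\fg_R$ and $G_{\ad}(R)$ on $S$ which are compatible with $\Ad$.
\end{lem}
\begin{proof}
\emph{Step 1: the Lie algebra.}
Let $\fs\subset\fg_R\times\End(S)$ be the Lie algebra generated by all pairs consisting of an element of some $\fp_{i,R}$ and a lift of it.
It is graded by weights and it surjects onto $\fg_R$.
Let $\fs_+$ be the set of such pairs over $\fh_R\oplus\fn_R$.
Let $\fs_-$ be generated by the homogeneous pairs over the $f_i[a]$.
Since $e_j\in\fp_i$, induction shows that $\fs_++\fs_-$ is stable under brackets with $\fh_R$, the $e_j[a]$ and the $f_i[a]$.
So it equals $\fs$.

Hence the kernel of $\fs\to\fg_R$ is the sum of $C$ and a part of negative degree.
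It has no part of degree $-1$.
A nonzero element of the kernel of the largest negative degree would commute with all $e_j[a]$, contradicting Lemma~\ref{lem:S}(3).
So the kernel is $C$, and $\fg_R$ acts projectively.
We let a root vector act by its homogeneous lift.

\emph{Step 2: compatibility with $L_i(R)$.}
The torus $T_{\ad}(R)$ is compatible with every $\fp_{j,R}$, hence with $\fg_R$.
Let $g\in\mathrm{SL}_2(R)$ map to $L_i(R)$, and let $\tilde g$ be a lift.
Fix $j\ne i$, and let $\mathfrak m^\pm\subset\fg_R$ be the sum of the root spaces for the roots in $\pm\alpha_j+\Z\alpha_i$.
For $X\in\mathfrak m^-$ put
\[
X^g=\tilde g\,(\Ad(g)^{-1}X)\,\tilde g^{-1}.
\]
It suffices to prove that $X^g=X$.

For $Y\in\fn^i_R$, the bracket of $Y$ and $X$ in $\fg_R$ lies in $\fp_{i,R}$.
So $b_g(Y,X)=[Y,X^g-X]$ is a scalar.
Conjugation by $\tilde g$ preserves weights modulo $\Z\alpha_i$.
Hence $b_g$ vanishes on the root spaces outside $\mathfrak m^+$.
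It is an $\fl_{i,R}$-invariant $C$-bilinear form on $\mathfrak m^+\times\mathfrak m^-$, and $b_{gg'}=b_g+g\cdot b_{g'}$.

The eigenvalues of $h_i$ on a root string are distinct modulo $p$.
So an invariant form pairs only opposite root spaces.
Thus $\alpha_i^\vee(C^\times)$ acts trivially on the space of invariant forms, and so does its normal closure $\mathrm{SL}_2(R)$.
Then $g\mapsto b_g$ is a homomorphism from a perfect group to an abelian group, and $b_g=0$.
Now $X^g-X$ commutes with $\fn^i_R$ and has $\lambda_i$-degree $-1$.
It vanishes by Lemma~\ref{lem:S}(3) for $S^i$.

\emph{Step 3: the group.}
The $L_i(R)$ generate $G_{\ad}(R)$.
So every element of $G_{\ad}(R)$ is induced by an operator, and we have to show that this operator is unique up to a scalar.
An operator inducing the identity commutes with all commutators of lifts, hence with all root vectors.

Let $\mu$ be the weight of a nonzero homogeneous operator which commutes with all root vectors.
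Conjugating by the simple reflections, we see that every Weyl conjugate of $\mu$ is also such a weight.
By Lemma~\ref{lem:S}(3) these conjugates have degree $\ge0$, and their sum is zero.
So $\hgt\mu=0$, and the operator is a scalar.
\end{proof}

For $a\in R$, we again write $x_\alpha(a)$ for the lift of order $p$.
The operator $x_{\alpha_i}(a)$ is the tensor product of an operator on $S^i$ and $x_+(a)$.
The former sends $zv_\fk$ to $(\Ad(x_{\alpha_i}(a))z)v_\fk$ for each lattice $\fk$ stable under $x_{\alpha_i}(a)$.
There are arbitrarily small such lattices which are graded by weights.
This and Lemma~\ref{lem:x} give \eqref{eq:expansion} for simple roots.

By Lemma~\ref{lem:fixed} and conjugation by $\tau^n$, the operator $x_+(a)$ is the identity on $V_{\fk_n}$ for small $a$.
So each vector of $S$ is fixed by $x_{\alpha_i}(a)$ for small $a$.
Both statements extend to all roots by Weyl conjugation.

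\begin{lem}\label{lem:linear}
Let $F$ be a field.
The $x_\alpha(a)$ with $a\in F$ define a smooth representation of $G_{\mathrm{sc}}(F)$.
In it, $\alpha_i^\vee(a)$ acts by $\eta_{\sigma_i}(a)\omega(\alpha_i^\vee(a))$, where $\eta_\sigma$ is a smooth character of $F^\times$ depending only on $\sigma$.
\end{lem}
\begin{proof}
We check Steinberg's presentation \cite[\S6]{St2}.
The additivity and commutator relations hold because each Weyl conjugate of $U(R)$ lifts uniquely.
Put $n_\alpha(a)=x_\alpha(a)x_{-\alpha}(-a^{-1})x_\alpha(a)$.
The relation $n_\alpha(a)x_\alpha(b)n_\alpha(a)^{-1}=x_{-\alpha}(-a^{-2}b)$ holds because both sides are lifts of order $p$.

It remains to see that $n_\alpha(a)n_\alpha(1)^{-1}$ is multiplicative in $a$.
Take a cocharacter $\xi$ of $T_{\ad}$ with $\langle\alpha,\xi\rangle=1$.
Then $\omega(\xi(a))$ conjugates $n_\alpha(1)$ to $n_\alpha(a)$.
The maps $a\mapsto n_\alpha(1)\omega(\xi(a))n_\alpha(1)^{-1}$ and $a\mapsto\omega((s_\alpha\xi)(a))$ are homomorphisms which agree projectively.
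So they differ by a character.
Hence $n_\alpha(a)n_\alpha(1)^{-1}$ is the product of a character and $\omega(\alpha^\vee(a))$.

For $\alpha=\alpha_i$, the group $\mathrm{SL}_2(F)$ acts on $S^i$ by $\omega$.
So the character comes from $M_i$ alone.
Smoothness follows from that of the root groups, since they generate open subgroups of $G_{\mathrm{sc}}(F)$ however small their entries are taken.
\end{proof}

\subsection{The theta functional}
Let $K$ be a global function field and $P$ a nonempty finite set of places.
In this subsection $F=\prod_{\nu\in P}K_\nu$.
Then $S(\fa)$ and the operators $\omega(g)$ and $x_\alpha(a)$ are the tensor products of the local ones.
Let $A_0$ be the ring of $P$-integers, and put $A=A_0\otimes C\subset R$.
By Serre duality, $\Omega_A^{1-n}$ is the exact annihilator of $\Omega_A^n$ under $\Res$, and $\Hom_C(A,C)=\Omega_R/\Omega_A$.

Take a $\lambda$-graded rational lattice $\fk$ with $\fk\cap\fa_A=0$.
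Take $\lambda$-homogeneous $y_1,\dots,y_d\in\fa\otimes F$ which form a basis of $\fa_R/(\fk+\fa_A)$.
By the PBW theorem, $V_\fk/\fa_AV_\fk$ has a basis of monomials in the $y_j$.
Its part of highest $\lambda$-degree is the line spanned by $y_1^{p-1}\cdots y_d^{p-1}v_\fk$.
Comparing symbols, we see that this class does not depend on the $y_j$ and is compatible with shrinking $\fk$.

So there is a unique $\lambda$-homogeneous $\fa_A$-invariant functional $\theta$ on $S(\fa)$ with value $1$ on this class.
It has the following properties.
\begin{itemize}
\item An $\fa_A$-invariant functional supported in one $\lambda$-degree is zero if this degree is higher than that of $\theta$. It is a multiple of $\theta$ if the degrees are equal. We call this \emph{maximality}.
\item $\theta$ is invariant under $\omega(L(A_0))$.
\item If $P$ is enlarged, the new functional sends $v\otimes v_0$ to $\theta(v)$.
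\end{itemize}

\begin{lem}\label{lem:theta}
Assume that each $\sigma_i$ is a generator of $\Omega_A^{1-p}$.
Then $\theta\colon S\to C$ is invariant under $x_{\pm\alpha_i}(A_0)$.
\end{lem}
\begin{proof}
The functional $\theta$ on $S^i$ is invariant under $x_{\pm\alpha_i}(A_0)$.
By maximality it kills the image of $\widetilde{e_i[a]}$ for $a\in A$.
So $\theta\otimes\theta$ on $S^i\otimes M_i$ is $\fn_A$-invariant.
It is homogeneous and has value $1$ on the above class, so it is $\theta$.
Hence we may assume that $S=M$.

For $\phi\in\Omega_A$, the functional $\theta\circ\gamma[\phi]$ is $\beta[A]$-invariant, so it is zero by maximality.
We claim that, for $\xi\in\Omega_R^{2-p}$,
\begin{equation}\label{eq:rational}
\theta\circ\Res(\xi\beta^{p-1})=0\iff\xi\in\Omega_A^{2-p}.
\end{equation}
Indeed, $\beta$ acts on $V_\fk/\beta[A]V_\fk=C[y_j]/(y_j^p)$ as $\sum y_j\phi_j$, where the $\phi_j$ form the dual basis of $\Omega_A\cap\fk^\perp$.
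So the left side of \eqref{eq:rational} says that the polynomial $\Res(\xi(\sum y_j\phi_j)^{p-1})$ vanishes for every $\fk$.
This means that $\xi$ annihilates all products of $p-1$ elements of $\Omega_A$, and these products span $\Omega_A^{p-1}$.

Let $a\in A$.
By \eqref{eq:rational}, $\theta\circ\Gamma_a[\phi]=0$ for $\phi\in\Omega_A$.
So $\theta\circ x_+(a)$ kills the images of $\beta[A]$ and $\gamma[\Omega_A]$.
Since $\gamma[\phi_j]$ acts as $-\partial/\partial y_j$, such a functional is a multiple of $\theta$.
Hence $\theta\circ x_+(a)=\theta$.

By maximality, $\theta\circ h[a]$ is a multiple of $\theta$ for $a\in A$.
Write this multiple as $\Res(a\phi)$ with $\phi\in\Omega_R$.
Then $\theta\circ(f[1]-\gamma[\phi])$ is $\beta[A]$-invariant, so it is zero.
Conjugating by $x_+(1)$ and subtracting, we get
\[
\theta\circ\bigl(h[1]-e[1]-\Res\phi-\Res(\phi\sigma\beta^{p-1})\bigr)=0.
\]
Only the last operator has degree $p-1$.
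So $\phi\in\Omega_A$ by \eqref{eq:rational}, and $\theta\circ h[A]=0$.
Then $\theta\circ f[A]=0$ by maximality.

Thus $\theta$ is invariant under $\slt\otimes A$, and so is $\theta\circ x_-(b)$ for $b\in A$.
The difference $\theta\circ x_-(b)-\theta$ is supported in higher degrees than $\theta$.
It is zero by maximality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:construction}}
\begin{lem}\label{lem:eta}
We have $\eta_\sigma=\chi_\sigma$.
\end{lem}
\begin{proof}
We work on $M$, and write $n(a)$ for $n_\alpha(a)$.
In $\mathrm{SL}_2(F)$ we have $x_+(a)=x_-(a^{-1})n(a)x_-(a^{-1})$.
Let $v$ be homogeneous and fixed by $x_-(\cO)$, and let $a^{-1}\in\cO$.
Then the component of highest degree of $x_+(a)v$ is
\begin{equation}\label{eq:top}
n(a)v=\eta_\sigma(a)\,\omega(\alpha^\vee(a))\,n(1)v.
\end{equation}

\emph{Assume first that $\sigma=\sum s_nt^n\in R_0^\times$.}
Then $\mathrm{SL}_2(\cO)$ fixes $v_0$ by Lemma~\ref{lem:fixed}, so $\eta_\sigma$ is trivial on $\cO^\times$.
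The highest component of $x_+(t^{-1})v_0$ is $\eta_\sigma(t)^{-1}v_{-2}$.
We have $v_{-2}=\prod(\beta_{-1}\beta_{-2})^{p-1}v_0$, the product being over the factors of $R$.
This is because the square of the determinant comparing an $\Fp$-basis of $\kappa$ with the idempotents of $\kappa\otimes C$ is in $\Fp^\times$.

For one factor, put $X=\beta_{-1}$ and $Y=\beta_{-2}$, and set the other variables to zero.
For $a=t^{-1}$, the equations \eqref{eq:ode} give $\partial_X\psi=(1+X^{p-1})\psi$ at $Y=0$, and $\partial_Y\psi=Q\psi$ with
\[
Q=\sum_{j=0}^{p-2}(-1)^js_{p-2-j}X^{p-1-j}Y^j.
\]
Hence
\[
\psi=\Bigl(\sum_{j<p}\frac{X^j}{j!}\Bigr)\Bigl(1+\int_0^YQ\,dY\Bigr).
\]
The coefficient of $X^{p-1}Y^{p-1}$ is $s_0$.
So $\eta_\sigma(t)=\prod s_0^{-1}=\chi_\sigma(t)$.

\emph{Assume next that $\sigma$ comes from a global field $K$.}
Let $a\in K^\times$, and take $P$ large.
By Lemma~\ref{lem:theta}, both $n(a)n(1)^{-1}$ and $\omega(\alpha^\vee(a))$ fix $\theta$.
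So $\prod_\nu\eta_{\sigma,\nu}(a)=1$.
Weil's reciprocity law gives $\prod_\nu\chi_{\sigma,\nu}(a)=1$.
The two families of characters agree at almost all places by the first case.
By weak approximation they agree everywhere.

\emph{In general}, $\eta_\sigma$ is smooth, hence trivial on $1+t\cO$.
So it is determined by its values on $t^{-1}\kappa^\times$.
Apply \eqref{eq:top} with $v=v_1$.
For $a=1$ and for $a\in t^{-1}\kappa^\times$, the operators $\Gamma_a[t^{-1}R_0]$ on $V_{\fk_1}$ depend only on $\sigma$ modulo $t^{2p}R_0$.
The same is then true of $x_+(a)v_1$, and so of $\eta_\sigma$.
It is clearly true of $\chi_\sigma$.
The truncation of $\sigma$ modulo $t^{2p}$ is a splitting which comes from $\kappa(t)$, so the second case applies.
\end{proof}

The group $G(F)$ is the quotient of $G_{\mathrm{sc}}(F)\rtimes T(F)$ by $T_{\mathrm{sc}}(F)$, embedded antidiagonally.
Let $G_{\mathrm{sc}}(F)$ act on $S$ as in Lemma~\ref{lem:linear}, and let $T(F)$ act by $\chi\omega$.
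The two actions of $T_{\mathrm{sc}}(F)$ agree by Lemma~\ref{lem:eta} and Definition~\ref{defn:parameter}.
This defines $\Pi(\rho)$ and proves Theorem~\ref{thm:construction}.

\section{Theorems}\label{sec:theorems}
Let $F$ be a field, put $\Pi=\Pi(\rho)$, and let $S_d$ be the part of $S$ of degree $d$.
The element $\tau^2$ lifts to $T(F)$, because $2\lambda_0$ is the sum of the positive coroots.
We use the following three facts.
\begin{itemize}
\item By \eqref{eq:expansion}, the leading term of a vector fixed by $x_\alpha(a)$, with $\alpha>0$, is killed by $e_\alpha[a]$.
\item A lift $n_0\in G(\Fp)$ of the longest Weyl element inverts $\lambda_0$. So $n_0S_d=S_{\delta-d}$ for an integer $\delta=\delta(\rho)$.
\item The leading terms of a nonzero $B(F)$-subrepresentation span $S$. Indeed, they span an $\fn_R$-submodule stable under $\omega(\tau^{\pm2})$, and Lemma~\ref{lem:S}(1) applies.
\end{itemize}

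\subsection{Admissibility}
\begin{lem}\label{lem:ideal}
Let $r,m_1,\dots,m_k$ be positive integers.
The elements $\prod_ja(z_j)^{m_j}-1$ with $a\in1+t^r\Fp[[t]]$ generate an ideal of finite codimension in $C[[z_1,\dots,z_k]]$.
\end{lem}
\begin{proof}
If not, the zero locus of the ideal contains a formal curve.
We get a nonempty finite set of nonzero $y\in sC[[s]]$ and integers $m_y>0$ such that $\prod a(y)^{m_y}=1$ for all $a$.
If $p\mid m_y$, replace $(y,m_y)$ by $(y^p,m_y/p)$ and merge equal terms.
This decreases $\sum m_y$, so we may assume that all $m_y$ are prime to $p$.

Let $e$ be the least valuation of the $y$.
Taking $a=1+t^N$, we get $\val(\sum m_yy^N)\ge2Ne$ for all $N\ge r$.
Inverting a Vandermonde matrix, we find that $\val(y^N)-2Ne$ is bounded below for every $y$.
This is false when $\val(y)=e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}(1)]
Let $G_r$ be the principal congruence subgroup of level $r\ge1$, and put $\fk=t^r\fk_0$.
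The leading term of a vector of $\Pi^{G_r}$ lies in $S^\fk$.
By Lemma~\ref{lem:S}(2), the degrees occurring in $\Pi^{G_r}$ are bounded below.
Since $n_0$ normalizes $G_r$, they are also bounded above.
The leading term is also fixed by $T_r=T(F)\cap G_r$.
So it suffices to prove that $(S^\fk_d)^{T_r}$ is finite-dimensional for each $d$.

By Lemma~\ref{lem:S}(2), we may replace $S_d^\fk$ by finitely many spaces $\tSym^k(\fn_R/\fk)$.
Symmetrization embeds such a space in $(\fn_R/\fk)^{\otimes k}$.
The dual of the latter is a finite sum of copies of $C[[z_1,\dots,z_k]]$.
For $a\in1+t^r\Fp[[t]]$, the transpose of $(2\lambda_0)(a)$ acts on each copy by $\prod a(z_j)^{m_j}$, where the $m_j$ are twice the heights of positive roots.
Now apply Lemma~\ref{lem:ideal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}(4)]
By Lemmas~\ref{lem:fixed} and~\ref{lem:tensor}, $v_0$ is fixed by $T(\cO)$ and all $x_{\pm\alpha_i}(\cO)$, hence by $G(\cO)$.
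So $\delta=0$.
A $G(\cO)$-fixed vector has only components of degree $\ge0$, and applying $n_0$ shows that it has degree $0$.
It lies in $S_0^{\fk_0}=Cv_0$.
\end{proof}

\subsection{Filtrations}
The powers of $t$ give $S$ a second grading $E$, the \emph{energy}.
It is defined by $E(v_0)=0$ and $E(e_\alpha[t^m])=-m$.
By the PBW theorem, $S$ has the bigraded dimensions of a truncated polynomial ring.
For each $\alpha>0$ and each factor of $R$, this ring has generators with $(E,\deg)=(m,\hgt\alpha)$ for $m\ge1$ and $(m,-\hgt\alpha)$ for $m\ge0$.
So $E\ge0$, each energy space is finite-dimensional, and $v_0$ spans the part with $E=\deg=0$.

Put $E_n=E+n\deg$.
Up to an additive constant, this is the transport of $E$ by $\omega(\tau^n)$.
In particular its minimum is $E_n(v_n)$.

An \emph{elementary vector} is a vector $y=e_\alpha[at^m]$ with $\alpha>0$ and $a\in\kappa$.
For such $y$, put $D(y)=x_\alpha(at^m)-1$.
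For a word $z=y_1\cdots y_k$ in elementary vectors, put $D(z)=D(y_1)\cdots D(y_k)\in\Fp[U(F)]$.
It acts on $\Pi$ as $z$ plus terms of higher degree.

\begin{lem}\label{lem:energy}
There is $c\ge0$ with the following property.
If $n\in\Z$ and $z$ is a word in elementary vectors of $\fk_{n+c}$, then $D(z)$ increases $E_n$ by at most $E_n(z)$.
\end{lem}
\begin{proof}
Take $c_0\ge0$ such that $t^{pc_0}\sigma_i\in t^{p-1}R_0$ for all $i$.
Let $a\in t^{c_0}R_0$.
Then $x_{\alpha_i}(a)$ does not increase $E$ on $S^i$, by its description before Lemma~\ref{lem:linear}.
On $M_i$ it fixes $v_0$ and commutes with $\beta$.
It conjugates $\gamma_m$ to a mode of $\Gamma_a$, all of whose terms have energy $\le-m$.
So it does not increase $E$ on $M_i$ either.

These elements generate $\tau^{c_0}U(R_0)\tau^{-c_0}$.
Hence $x_\alpha(at^{c_0\hgt\alpha})$ does not increase $E$, for $\alpha>0$ and $a\in\kappa$.
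Conjugate this by an element $\xi(t)\in T_{\ad}(F)$.
We find that the term of weight $l\alpha$ in $x_\alpha(at^m)$ increases $E$ by at most $-l(m-c_0\hgt\alpha)$.
If $l\ge2$ and $m\ge2c_0\hgt\alpha$, this is at most $-m$.
The term of weight $\alpha$ has energy exactly $-m$.
This proves the lemma for $n=0$ with $c=2c_0$, and conjugation by $\tau^n$ gives the general case.
\end{proof}

\subsection{The socle}
Put $U_0=U(\cO)$.
A vector of $\Pi^{U_0}$ has the form $\ell v_0$ plus terms of positive degree, and this defines a functional $\ell\colon\Pi^{U_0}\to C$.

\begin{lem}\label{lem:invariant}
The functional $\ell$ is nonzero.
\end{lem}
\begin{proof}
Let $S'$ be the finite-dimensional subspace on which $E_{-c}\le0$.
For each $d\ge1$ we construct $v\in S'$, with leading term $v_0$, such that
\begin{equation}\label{eq:approx}
(x_\alpha(a)-1)v\in S_{\ge d+\hgt\alpha}\qquad(\alpha>0,\ a\in\cO).
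\end{equation}
For $d=1$ take $v=v_0$.

Given $v$, let $\zeta(e_\alpha[a])$ be the component of degree $d+\hgt\alpha$ of $(x_\alpha(a)-1)v$.
It is additive in $a$ and vanishes for small $a$, so it extends $C$-linearly to $\fk_0$.
For root elements $x,x'$ of $U_0$ we have $(x-1)^p=0$ and
\[
(x-1)(x'-1)-(x'-1)(x-1)=(xx'x^{-1}x'^{-1}-1)x'x.
\]
Applying these identities to $v$, we see that $\zeta$ is a restricted cocycle.
By Lemma~\ref{lem:S}(4), there is $w\in S_d$ with $\zeta(y)=-yw$.
By Lemma~\ref{lem:energy}, the components of $w$ with $E_{-c}>0$ are killed by $\fk_0$, so we can drop them.
Then $v+w\in S'$ satisfies \eqref{eq:approx} for $d+1$.

For large $d$ we have $S'\cap S_d=0$.
So the process becomes stationary at a $U_0$-invariant vector.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}(2)]
Let $T^+$ be the monoid of $s\in T(F)$ with $sU_0s^{-1}\subset U_0$.
For $s\in T^+$, take elementary vectors $y_1,\dots,y_k$, grouped by roots, which form a basis of $\fk_0/\Ad(s)\fk_0$.
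Put $z_s=y_1^{p-1}\cdots y_k^{p-1}$.
Since $(x-1)^{p-1}=\sum_{j<p}x^j$, the element $D(z_s)$ is the sum of a set of representatives of $U_0/sU_0s^{-1}$.
So $H_s=D(z_s)s$ gives the usual Hecke action of $T^+$ on $\Pi^{U_0}$.

The vector $z_s\omega(s)v_0$ has $E=\deg=0$ and has the same symbol as $v_0$.
So it is $v_0$, and $\ell\circ H_s=\chi(s)\ell$.

Let $w\in S$ be bihomogeneous of degree $d>0$, and let $s=\tau^{2r}$.
By Lemma~\ref{lem:energy}, the components of $H_sw$ satisfy
\[
E_{-c}\le E(w)-(2r+c)d.
\]
Since $E_{-c}$ is bounded below, we get
\begin{equation}\label{eq:kill}
H_{\tau^{2r}}w=0\qquad(w\in S_{>0},\ r\gg0).
\end{equation}

In particular $H_{\tau^2}$ is locally nilpotent on $\ker\ell$.
By Lemma~\ref{lem:invariant}, it has a unique eigenvector $v^{\mathrm{ord}}\in\Pi^{U_0}$ with $\ell(v^{\mathrm{ord}})=1$.
The operators $H_s$ commute on $\Pi^{U_0}$, so $H_sv^{\mathrm{ord}}=\chi(s)v^{\mathrm{ord}}$ for all $s\in T^+$.

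A nonzero subrepresentation of $\Pi$ contains a vector $w$ with leading term $v_0$.
By \eqref{eq:kill}, $H_{\tau^{2r}}w=\chi(\tau^{2r})v^{\mathrm{ord}}$ for large $r$.
So every nonzero subrepresentation contains $v^{\mathrm{ord}}$.
Hence the subrepresentation $\pi$ generated by $v^{\mathrm{ord}}$ is irreducible, and it is the socle.

For an admissible $\pi$, the space $\Hom_{G(F)}(\Ind_{\overline B(F)}^{G(F)}\chi,\pi)$ is the $\chi$-eigenspace for the Hecke action of $T^+$ on $\pi^{U_0}$.
This is Emerton's adjunction for ordinary parts \cite{Em1}, proved for $F$ of any characteristic in \cite{Vi}.
So $\pi$ is a quotient of this principal series.
\end{proof}

\subsection{Recovering the parameter}
\begin{lem}\label{lem:rigid}
Every $U(F)$-equivariant map $\Phi\colon\Pi(\rho)\to\Pi(\rho')$ sends $S_d$ into $S_{\ge d}$.
\end{lem}
\begin{proof}
Let $v$ be bihomogeneous of degree $d$ with $\Phi(v)\ne0$.
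Let $w$ be the leading term of $\Phi(v)$ and $d'$ its degree.
Let $c$ be the constant of Lemma~\ref{lem:energy} for $\rho$.

For $n\ll0$, the vector $w$ lies in a finite-dimensional module $\bu(\fk_{n+c})v_m$.
Take a word $z$ in elementary vectors of $\fk_{n+c}$, of maximal length such that $zw\ne0$.
Then $zw$ is $\fk_{n+c}$-invariant, so it is a multiple of $v_{n+c}$.
The components of $w$ have $E_n\ge nd'$.
Hence
\[
E_n(z)\le E_n(v_{n+c})-nd'.
\]

The vector $D(z)\Phi(v)$ has leading term $zw$, so $D(z)v\ne0$.
By Lemma~\ref{lem:energy}, this forces $E_n(v_n)\le E(v)+nd+E_n(z)$.
Combining the two inequalities, we get
\[
n(d'-d)\le E(v)+E_n(v_{n+c})-E_n(v_n)=E(v)+E(v_c).
\]
Letting $n\to-\infty$ gives $d'\ge d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}(3)]
Let $\Phi\colon\Pi(\rho)\to\Pi(\rho')$ be a nonzero $G(F)$-equivariant map.
Put $\delta'=\delta(\rho')$.
By Lemma~\ref{lem:rigid} and its conjugate by $n_0$, the components of $\Phi$ have degrees between $0$ and $\delta'-\delta$.
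In particular $\delta\le\delta'$.

Assume that $\Phi$ is an isomorphism or that $\rho=\rho'$.
Then $\delta=\delta'$, and $\Phi$ has degree $0$.
By \eqref{eq:expansion}, it intertwines the operators $e_\alpha[a]$ for all $\alpha\in\Sigma$ and $a\in F$.
So it commutes with $\fn_R$, and it is a scalar by Lemma~\ref{lem:S}(3).

Thus the two actions of $G(F)$ on $S$ are equal.
The action of $T(F)$ gives $\chi=\chi'$.
By \eqref{eq:Wakimoto}, the operator $f_i[1]$ gives $\partial\sigma_i/\sigma_i=\partial\sigma_i'/\sigma_i'$.
So $\sigma_i'=b^p\sigma_i$ for some $b\in R$.
Applying $\mathcal C$ to $\sigma_i'\,dt$ gives $b=1$.
\end{proof}

\subsection{Automorphic forms}
\begin{proof}[Proof of Theorem~\ref{thm:global}]
Let $\Pi_\bA$ be the restricted tensor product with respect to the vectors $v_0$.
It is the union of the spaces $S$ attached to the finite sets $P$ of places.
The functionals $\theta$ are compatible, so they define a homogeneous functional $\theta$ on $\Pi_\bA$.

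Take $P$ large.
By Lemma~\ref{lem:theta}, $\theta$ is invariant under any given element of $x_{\pm\alpha_i}(K)$.
It is invariant under $T(K)$, because $\chi$ is trivial on $T(K)$.
These groups generate $G(K)$.
So
\[
\Theta(v)(g)=\theta(gv)
\]
defines an equivariant map $\Theta\colon\Pi_\bA\to C^\infty(G(K)\backslash G(\bA),C)$.

Suppose that the kernel of $\Theta$ meets the space $S$ of some $P$ nontrivially.
The intersection is stable under $B(F)$, where $F=\prod_{\nu\in P}K_\nu$.
As in the case of a field, its leading terms span $S$.
So it contains a vector $v$ such that $\theta$ does not vanish on the leading term of $v$.
Since $\theta$ is homogeneous, $\theta(v)\ne0$, which is a contradiction.
Hence $\Theta$ is injective.

Fix a place with uniformizer $t$.
By reduction theory \cite{Ha}, there is a compact set $Y\subset G(\bA)$ such that $G(\bA)$ is the union of the sets $G(K)\xi(t)^{-1}Y$, where $\xi$ runs over the dominant cocharacters of $T$.
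For a given $v$, the set $Yv$ is finite.
The operator $\xi(t)^{-1}$ raises the degree by a fixed positive multiple of $\sum_{\alpha>0}\langle\alpha,\xi\rangle\hgt\alpha$.
So $\theta$ vanishes on $\xi(t)^{-1}Yv$, except for finitely many $\xi$ modulo central cocharacters.
This proves the statement on supports.
\end{proof}

We finish with a case in which a supersingular Hecke eigenvalue appears.
It is modeled on the $p$-torsion of a versal deformation of a supersingular elliptic curve, where $\sigma$ is the inverse square of the Hasse invariant.

\begin{prop}\label{prop:ss}
Let $G=\mathrm{GL}_2$ and $\rho=(\chi,\sigma)$ with $\sigma\in t^{-2}R_0^\times$.
Assume that $\chi(\mathrm{diag}(a,b))=N_{\kappa/\Fp}(b/a)$ for $a,b\in\kappa^\times$.
Then $\Pi(\rho)$ contains a nonzero $G(\cO)$-fixed vector which is killed by the spherical Hecke operator $\mathsf T$ of $s=\mathrm{diag}(t,1)$.
\end{prop}
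\begin{proof}
Put $v=(\prod\beta_{-1})v_0$, the product being over the factors of $R$.
It is fixed by $T(\cO)$.
To check invariance under the root groups we treat one factor.

Since $s_{-1}=0$, we have $u\in-2t^{-1}+tR_0$.
By \eqref{eq:Wakimoto}, $\slt\otimes R_0$ kills $\beta_{-1}v_0$.
The only $\fk_0$-invariant vectors of lower degree are the multiples of $v_0$, and $h[1]v_0=-2v_0$.
So $x_-(\cO)$ fixes $v$, as in Lemma~\ref{lem:fixed}.
For $a\in R_0$, the solution of \eqref{eq:ode} is $\psi=1+a(0)^ps_{-2}\beta_{-1}^{p-1}\beta_{-2}$.
So $x_+(\cO)$ fixes $v$ as well.

We have $\mathsf Tv=H_sv+\mathrm{diag}(1,t)v$.
The second term has higher degree than $v$.
So do all components of the first, because $z_s\omega(s)v=(\prod\beta_0)v_0=0$.
But $n_0$ fixes $v$ and $\mathsf Tv$, and it reflects degrees about $\deg v$.
Hence $\mathsf Tv=0$.
\end{proof}

\end{document}
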